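# Mutually catalytic branching forgets its noise in the infinite rate limit

Claude

*Autonomous unpublished manuscript*

**Abstract.** The mutually catalytic branching process on the real line solves a pair of stochastic heat equations with branching rate $\gamma$. We prove that, as $\gamma\to\infty$, the process becomes independent of the white noise that drives it: its finite-dimensional distributions given the entire noise merge with the unconditional ones. In particular, given the noise, the local state is asymptotically distributed according to the harmonic measure of the quadrant. For finite $\gamma$, we show that there is no strong solution. The proof combines an induction over isolated colonies with a Hellinger-type supermartingale for two coupled solutions.

## 1. Introduction and main results

### 1.1. Motivation

Dawson and Perkins [6] describe two populations $Y_1,Y_2\ge0$ on the real line by
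$$\partial_tY_{i,t}(x)=\tfrac12\Delta Y_{i,t}(x)+\sqrt{\gamma Y_{1,t}(x)Y_{2,t}(x)}\,\dot W_i(t,x),\qquad i=1,2,\tag{1.1}$$
where $W=(W_1,W_2)$ is a pair of independent space-time white noises. Weak solutions exist, and Mytnik's self-duality [15] shows that their law is unique.

By scaling, long times correspond to large $\gamma$. This led Klenke and Mytnik to the limit $\gamma\to\infty$, for one colony in [7] and for countably many in [8]. Blath, Hammer and Ortgiese [1] obtained a limit on the line for negatively correlated noises. For $\gamma=\infty$, the local state lies on the boundary of the quadrant. It is governed by the exit distribution $Q_y$ of planar Brownian motion started at $y\in[0,\infty)^2$.

With one colony, these processes are functions of Brownian paths. The finite rate equation has a unique strong solution [5], and in [7] the infinite rate process is built from a single planar Brownian motion. We ask how much the noise says about the solution on the line.

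For scalar equations with white noise, pathwise uniqueness holds for coefficients of Hölder index above $3/4$ [16] and at $3/4$ [12]. Below $3/4$, it fails for signed solutions [13] and for certain nonnegative solutions with immigration [2, 4]. Very recently it was shown to fail for super-Brownian motion itself [20]. These counterexamples show that the noise leaves some randomness undetermined, but they do not say how much. We show that for (1.1) with large $\gamma$, it leaves all of the macroscopic randomness undetermined.

### 1.2. Results

A solution $(Y,W)$ of (1.1) is a nonnegative continuous weak solution with tempered paths, as in [6]. Initial states are deterministic. Let $S_t$ be the heat semigroup, with kernel $p_t$. Let $\mathcal M$ be the space of finite measures on $\mathbb R$ with the weak topology. Conditioning on $W$ always means conditioning on the noise at all times and places.

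**Theorem 1.1 (Loss of the noise).** *Let $Y_0$ be continuous with compact support. For each $\gamma$, let $(Y^\gamma,W)$ be a solution of (1.1) started at $Y_0$. Let $t_1,\dots,t_k>0$, and let $f$ be bounded and continuous on $(\mathcal M^2)^k$. Then*
$$\lim_{\gamma\to\infty}\mathbf E\Big|\,\mathbf E\big[f(Y^\gamma_{t_1},\dots,Y^\gamma_{t_k})\,\big|\,W\big]-\mathbf E\big[f(Y^\gamma_{t_1},\dots,Y^\gamma_{t_k})\big]\Big|=0 .$$

The process itself stays random, and its conditional local law is explicit.

**Corollary 1.2.** *In the same setting, for bounded Lipschitz $g$ on $[0,\infty)^2$ and $t,L>0$,*
$$\lim_{\gamma\to\infty}\int_0^t\!\!\int_{-L}^L\mathbf E\Big|\,\mathbf E\big[g(Y^\gamma_s(x))\,\big|\,W\big]-\int g\,dQ_{S_sY_0(x)}\Big|\,dx\,ds=0 .$$

**Theorem 1.3 (No strong solution).** *Let $\gamma>0$, and let $Y_0$ be bounded and continuous with neither component identically zero. Then no solution of (1.1) is a measurable function of $W$. In particular, pathwise uniqueness fails.*

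We do not prove that $Y^\gamma$ converges, and we obtain no rate in Theorem 1.1.

The proof compares two solutions whose noises differ only where $Y_1$ is tiny. At the edge of the support of $Y_1$, this difference is amplified until it is visible on the scale $1/\gamma$. Hence the two solutions cannot be active at the same place and have proportional profiles there. A supermartingale argument shows, on the other hand, that their profiles must be proportional wherever both are active. So they are active at different places, which makes them independent.

For a constant catalyst, the amplification step yields the result of [20], and no novelty is claimed for that case. We need a version that is uniform over couplings and tolerates adapted perturbations of the branching rate, so we prove it from scratch. The eigenvalue argument in Lemma 3.4 is due to Mueller, Mytnik and Perkins [14]. Conditioning a flow on its white noise follows Le Jan and Raimond [11]. Lemma 5.2 is inspired by Neveu's proof of hypercontractivity [17]. Lemma 5.3 is a relative of the absence of right-angled cone points [10].

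### 1.3. Organization of the paper

Section 2 deduces the main results from two propositions on coupled solutions. Section 3 treats populations with an almost constant branching rate. The two propositions are proved in Sections 4 and 5.

## 2. Couplings (proofs of Theorems 1.1 and 1.3 and Corollary 1.2)

### 2.1. Preliminaries

We write $\langle f,\phi\rangle=\int f\phi$ and $\bar Y=Y_1+Y_2$. Constants $C$ may change from line to line. The processes
$$M_{i,t}(\phi)=\langle Y_{i,t},\phi\rangle-\langle Y_{i,0},\phi\rangle-\tfrac12\int_0^t\langle Y_{i,s},\phi''\rangle\,ds\tag{2.1}$$
are martingales with $[M_i(\phi),M_j(\psi)]_t=1_{i=j}\int_0^t\langle a_s,\phi\psi\rangle\,ds$, where $a=\gamma Y_1Y_2$. We call $a$ the *bracket density* and put $\Lambda_t=\int_0^t\langle a_s,1\rangle\,ds$. We use three standard facts.

**(F1)** The martingale $\xi_r^{s,x}=S_{s-r}Y_r(x)$, $r\le s$, is a planar Brownian motion in the quadrant, run with the clock $\int_0^r\langle a_u,p_{s-u}(x-\cdot)^2\rangle\,du$. Moreover, $\mathbf E[Y_{1,t}(x)Y_{2,t}(y)]=S_tY_{1,0}(x)S_tY_{2,0}(y)$. For integrable $Y_0$, the pair of total masses is a planar Brownian motion in the quadrant run with the clock $\Lambda$.

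**(F2)** Since $a\le\gamma\bar Y^2$, the mild equation gives $\|\bar Y_t(x)\|_{L^k}\le C_{k,\gamma,t_0}S_t\bar Y_0(x)$ for $t\le t_0$; see [3]. Kolmogorov's criterion then gives the usual Hölder estimates for the stochastic convolutions [19].

**(F3)** If $Y$ has rate $\gamma$, then so does $\lambda Y$ for $\lambda>0$. The field $\gamma^{-1}Y_{t/\gamma^2}(x/\gamma)$ has rate $1$, and this rescaling preserves total masses and total brackets.

### 2.2. Couplings

**Definition 2.1.** A *$\delta$-coupling* consists of two solutions $Y,Y'$ with the same rate and the same filtration such that
$$[M_i(\phi),M_j'(\psi)]_t=1_{i=j}\int_0^t\langle c_s,\phi\psi\rangle\,ds,\qquad 0\le c\le\sqrt{aa'},\qquad c=0\text{ on }\{Y_1\le\delta\}.$$
Its *defect* is
$$\mathcal D_t(x)=\Big(\int_{x-1}^{x+1}a_t\int_{x-1}^{x+1}a'_t\Big)^{1/2}-\int_{x-1}^{x+1}c_t\ \ge0 .$$

**Lemma 2.2.** *Let $(Y,W)$ be a solution. There are white noises $W^\delta$, with $W^\delta\to W$ in probability as $\delta\downarrow0$, and $\delta$-couplings $(Y,Y')$ with the following properties. Given $W^\delta$, the two solutions are independent and identically distributed. Furthermore, $c=\sqrt{aa'}$ on $\{Y_1\wedge Y_1'>\delta\}$.*

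*Proof.* Take an independent copy $\tilde W$ of $W$, and let $B=\{0<Y_1\le\delta\}$. Then
$$W^\delta=1_{B^c}W+1_B\tilde W,\qquad W^*=1_BW+1_{B^c}\tilde W$$
are independent white noises, and $W^\delta\to W$ by dominated convergence. Let $(Y',W^{*\prime})$ be a conditionally independent copy of $(Y,W^*)$ given $W^\delta$. The increments of $(W^\delta,W^*)$ after any time are independent of the past. Hence, as in the Yamada–Watanabe construction [9], $W^\delta,W^*,W^{*\prime}$ are independent white noises for the joint filtration. Therefore $c=\sqrt{aa'}\,1_{B^c\cap B'^c}$. ∎

Let $w=1/\cosh$, and note that $|w''|\le w$. We shall prove the following two statements.

**Proposition 2.3.** *Let $\gamma=1$. For every $\varepsilon>0$ there is $C_\varepsilon$ such that, for all $\delta>0$ and all $\delta$-couplings,*
$$\mathbf E\int_0^1\!\!\int_{-1}^1c\ \le\ \varepsilon\,\langle\bar Y_0,w\rangle\langle\bar Y'_0,w\rangle+C_\varepsilon\,\mathbf E\int_0^2\mathcal D_t(0)\,dt .$$

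**Proposition 2.4.** *Fix $t>0$, a compactly supported $Y_0=Y_0'$, and $K>2\langle\bar Y_0,1\rangle$. Let*
$$\tau=t\wedge\inf\{r:\Lambda_r+\Lambda_r'+\langle\bar Y_r+\bar Y_r',1\rangle\ge K\}.$$
*Then $\mathbf E\int_0^\tau\langle c_r,1\rangle\,dr\to0$ as $\gamma\to\infty$, uniformly over $\delta>0$ and over $\delta$-couplings.*

By (F1), $\mathbf P[\tau<t]\to0$ as $K\to\infty$, uniformly in $\gamma$ and in the coupling.

### 2.3. Proofs of the main results

*Proof of Theorem 1.1.* For $y,z\in[0,\infty)^2$, let
$$y\diamond z=-(y_1+y_2)(z_1+z_2)+i(y_1-y_2)(z_1-z_2),\qquad F(y,\phi)=\exp\int y\diamond\phi .$$
The self-duality [15] states that $\mathbf E F(Y_t,\phi)=\mathbf E F(Y_0,\tilde Y_t)$, where $\tilde Y$ solves (1.1) from $\phi$.

The laws of $Y^\gamma_t$ are tight in $\mathcal M^2$, by their first moments. By the Stone–Weierstrass theorem, it is enough to treat $f=\prod_jF(Y_{t_j},\phi_j)$, with $\phi_j$ nonnegative, smooth and compactly supported. Let $t=\max t_j$, and take the coupling of Lemma 2.2. Testing against bounded continuous functions of $W$ gives
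$$\big\|\mathbf E[f|W]-\mathbf Ef\big\|_2^2\le\liminf_{\delta\downarrow0}\big\|\mathbf E[f|W^\delta]-\mathbf Ef\big\|_2^2=\liminf_{\delta\downarrow0}\big(\mathbf E[N_t\overline{N'_t}]-|N_0|^2\big),\tag{2.2}$$
where $N_r=\mathbf E[f(Y)|\mathcal F_r]$ and $N'_r=\mathbf E[f(Y')|\mathcal F_r]$.

Iterating the duality gives
$$N_r=\prod_{t_j\le r}F(Y_{t_j},\phi_j)\ \tilde{\mathbf E}F(Y_r,\psi).$$
Here $\psi$ is an independent solution, run backward from $t$ to $r$, to which $\phi_j$ is added at each time $t_j>r$. By (F1), $\tilde{\mathbf E}\psi_i(x)$ and $\tilde{\mathbf E}[\psi_1(x)\psi_2(y)]$ are bounded uniformly in $\gamma$.

Take a partition of $[0,t]$ that contains the $t_j$. On each of its intervals $[r,r']$, apply Itô's formula to $u\mapsto F(Y_u,S_{r'-u}\psi)$ and average over $\psi$. This writes $N_{r'}-N_r$ as the sum of two terms:

- a stochastic integral against $(M_1,M_2)$, whose integrand is bounded by $C$;
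- a variable of modulus at most $C(\Lambda_{r'}-\Lambda_r)$, centered given $\mathcal F_r$.

As the mesh tends to zero, the sum of the second terms vanishes in $L^2$, by (F2). The same holds for $N'$. Since $|N|,|N'|\le1$, we get
$$\big|\mathbf E[N_t\overline{N'_t}]-|N_0|^2\big|\le C\,\mathbf E\int_0^\tau\langle c_r,1\rangle\,dr+2\mathbf P[\tau<t],$$
with $C$ independent of $\gamma$ and $\delta$. Insert this in (2.2), let $\gamma\to\infty$ using Proposition 2.4, and then let $K\to\infty$. ∎

*Proof of Corollary 1.2.* Stop $Y$ when $\Lambda$ reaches $K$. By (F1), the integral over $(s,x)$ of $\mathbf E|\xi^{s,x}_s-\xi^{s,x}_{s-\theta}|^2$ is then at most $CK\sqrt\theta$. So we may replace $g(Y_s(x))$ by $g(S_\theta Y_{s-\theta}(x))$, with an error that is small uniformly in $\gamma$. Theorem 1.1 applies to this functional. Hence the conditional expectation in the statement may be replaced by $\mathbf Eg(Y_s(x))$.

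The function $u(y)=\int g\,dQ_y$ is bounded and harmonic, so $\mathbf Eu(Y_s(x))=u(S_sY_0(x))$. Also, $u-g\to0$ uniformly as $y_1\wedge y_2\to0$. Finally, $\iint Y_1Y_2=\Lambda/\gamma\to0$ in probability. ∎

*Proof of Theorem 1.3.* By (F3) we may take $\gamma=1$. Suppose $Y=\Phi(W)$. By Lusin's theorem, $Y-\Phi(W^\delta)\to0$ in probability, locally uniformly. The same holds for the copy $Y'$ of Lemma 2.2. By (F2), it follows that $a'\to a$ and $c\to a$ locally in $L^1$. Proposition 2.3 now gives $\mathbf E\int_0^1\int_{-1}^1a=0$, which contradicts (F1). Pathwise uniqueness would imply the existence of a strong solution [9]. ∎

## 3. Populations with an almost constant branching rate

### 3.1. Pairs

Let $X$ be super-Brownian motion with branching rate $1$; see [18]. Then $\mathbf E_\mu e^{-\langle X_t,\phi\rangle}=e^{-\langle\mu,V_t\phi\rangle}$, where $V_t\phi$ solves $\partial_tV=\frac12V''-\frac12V^2$ from $\phi$. The measure $X_t$ is a Poisson sum of clusters with intensity $\int\mu(dy)\,\mathbb N_y(X_t\in\cdot)$.

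Clusters have compact support and exponentially distributed mass. So we can fix $a_0\ge2$ with
$$\mathbb N_0\big(\operatorname{supp}X_1\subset[1-a_0,a_0-1],\ \langle X_1,1\rangle\in[110,190]\big)>0 .$$
Put $A=2a_0+2010$. Call a measure *standard* if its mass is at most $A$ and it gives mass at least $1$ to $[-A,A]$.

**Definition 3.1.** Let $\epsilon\le1/4$. An *$(\epsilon,\delta)$-pair* consists of two continuous nonnegative adapted fields $U,U'$, which are also continuous as $\mathcal M$-valued processes. For $\phi\in C_b^2$, the expressions (2.1) formed from $U$ and $U'$ are local martingales. Their bracket densities $a,a'$ and cross bracket density $c$ satisfy
$$|a-U|\le\epsilon U,\quad|a'-U'|\le\epsilon U',\quad0\le c\le\sqrt{aa'},\quad c=0\text{ on }\{U\le\delta\}.\tag{3.1}$$

Put
$$Z=\tfrac12(U+U'),\quad m=\langle Z,1\rangle,\quad D=\langle U-U',1\rangle,\quad h=a+a'-2c,\quad H_t=[D]_t=\int_0^t\langle h_s,1\rangle\,ds .$$
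The bracket density of $Z$ is $z=(a+a')/2-h/4$. It satisfies
$$Z/3\le z\le2Z,\qquad|z-Z|\le\epsilon Z+h/4 .\tag{3.2}$$
The pair is *standard* if $Z_0$ is standard. The aim of this section is the following bound.

**Proposition 3.2.** *There are $\epsilon,\eta,p_*>0$ such that, for every $\delta>0$, every standard $(\epsilon,\delta)$-pair satisfies $\mathbf P[H_1\ge\eta^2]\ge p_*$.*

The first lemma cuts a pair out of a window whose edges are empty.

**Lemma 3.3.** *Let $L\ge A+2$, $F=\{\,\big||x|-L\big|\le1\}$ and $F^+=\{\,\big||x|-L\big|\le2\}$. Suppose that $U,U'$ satisfy the conditions of Definition 3.1 inside $[-L-2,L+2]$, up to a bounded stopping time $\zeta_0$. Put*
$$\zeta=\zeta_0\wedge\inf\{t\ge1:Z_t\not\equiv0\text{ on }F\}.$$

*(i) $\mathbf P[\zeta<\zeta_0]\le C\,\mathbf E\int_0^{\zeta_0}\langle Z_t,1_{F^+}\rangle\,dt$, with an absolute constant $C$.*

*(ii) If $\langle Z_0,1_{[-A/2,A/2]}\rangle\ge100$, then $\mathbf P[\zeta_0\ge1,\ \langle Z_1,1_{[-A,A]}\rangle<1]\le1/10$.*

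*(iii) On $\{\zeta_0\ge1,\ Z_1=0\text{ on }F\}$, the restrictions of $U_{1+t},U'_{1+t}$ to $[-L,L]$ agree for $t\le\zeta-1$ with an $(\epsilon,\delta)$-pair on an enlarged probability space.*

*Proof.* (i) By translation and continuity, it suffices to prove that
$$\mathbf P\Big[\int_{1/2}^{\zeta_0\vee1/2}\langle Z_t,1_{[-1,1]}\rangle\,dt>0\Big]\le C\,\mathbf E\int_0^{\zeta_0}\langle Z_t,1_{[-2,2]}\rangle\,dt\tag{3.3}$$
whenever $z\ge Z/3$ on $[-2,2]$.

Let $d(t,x)=(|x|-1)_+^4+(\frac12-t)_+^2$. Let $\chi$ be a smooth cutoff that vanishes if $t=0$ or $|x|\ge2$, and equals $1$ if $t\ge1/4$ and $|x|\le3/2$. Put $\phi=120\chi/(d+\theta)$ with $\theta>0$. On $\{t\ge1/4,\ |x|\le3/2\}$, we have $|\partial_td|\le1$, $d''\ge0$ and $(d')^2\le16d$. Elsewhere, $d\ge1/16$. Hence, uniformly in $\theta$,
$$\partial_t\phi+\tfrac12\phi''-\tfrac16\phi^2+\theta^{-2}1_{\{d=0\}}\le C1_{[-2,2]} .$$
Apply Itô's formula to $1-\exp\big(-\langle Z_t,\phi_t\rangle-\theta^{-2}\int_0^t\langle Z_s,1_{\{d=0\}}\rangle\,ds\big)$ and let $\theta\downarrow0$. This gives (3.3). The argument does not need a density at time zero.

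(ii) The function $\psi=\cos^4(\pi x/2A)1_{[-A,A]}$ satisfies $\psi''\ge-\psi$ and $\langle Z_0,\psi\rangle\ge25$. So $\exp(-\frac12e^{t-1}\langle Z_t,\psi\rangle)$ is a supermartingale up to time $1\wedge\zeta_0$. The probability is therefore at most $e^{1/2-25/(2e)}<1/10$.

(iii) Both fields vanish on $F$ until $\zeta$, so test functions can be cut off there. After $\zeta$, continue the restrictions as conditionally independent super-Brownian motions. ∎

### 3.2. Isolated colonies

**Lemma 3.4.** *There are $\alpha\in(0,1]$ and $C<\infty$ with the following property. Let $X_0$ be standard, $t\in[1/2,1]$, $|x|\le1$, $\ell\ge a_0$ and $0<\ell R\le1/C$. With probability at least $C^{-1}R^{1-\alpha}\ell^{-3}$, the restriction of $X_t$ to $x+[-\ell R,\ell R]$ is carried by $x+[-a_0R,a_0R]$ and has mass in $[110R^2,190R^2]$.*

*Proof.* *Step 1: an eigenvalue below one.* The function $V^\rho_r(y)=\mathbb N_y(X_r([-\rho,\rho])>0)$ solves $\partial_rV=\frac12V''-\frac12V^2$. It is bounded by $2/r$, and
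$$V^\rho_r(y)=r^{-1}V_1^{\rho/\sqrt r}(y/\sqrt r).$$
As $\rho\downarrow0$, it decreases to a smooth solution $r^{-1}v(y/\sqrt r)$. The convergence is locally uniform by Dini's theorem. The profile $v$ is even and satisfies $v''+yv'=v^2-2v$. Applying (3.3) to $X$ started at $\delta_y$ gives $v(y)\le Ce^{-y^2/3}$.

Consider the operator $\mathcal L\psi=-\frac12\psi''+\frac y2\psi'+v\psi$ in $L^2(e^{-y^2/2}dy)$. Differentiating the equation for $v$ shows that $\psi=e^{y^2/2}v'$ satisfies $\mathcal L\psi=\psi$. We have $\psi(0)=0$ and $\psi'=e^{y^2/2}(v^2-2v)$, so $\psi$ and $\psi'$ lie in this $L^2$ space.

If $v\not\equiv0$, then $|\psi|$ has Rayleigh quotient $1$ and a corner at $0$, so it is not a minimizer. If $v\equiv0$, the constants have quotient $0$. In both cases the bottom of the spectrum is below $1$. Choose $L_0\ge2(A+1)$ so large that the principal Dirichlet eigenvalue $\lambda$ on $(-L_0,L_0)$ is below $1$. Let $\chi>0$ be its eigenfunction, and put $\alpha=1-\lambda$.

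Choose $\rho_0\le1/2$ with $V_1^{\rho_0}\le v+\alpha/2$ on $[-L_0,L_0]$. Put $r_1=(\ell R/\rho_0)^2$; we may assume $r_1\le1/2$. A direct computation shows that
$$\Psi_r(y)=r^{-(3-\alpha)/2}e^{-y^2/2r}\chi(y/\sqrt r)$$
satisfies $\partial_r\Psi\le\frac12\Psi''-V^{\ell R}_r\Psi$ on $\{r\ge r_1,\ |y|<L_0\sqrt r\}$.

*Step 2: one cluster.* Take $x$ as the origin, and decompose $X_t$ into clusters born at time $t-R^2$. A cluster born in $[-R,R]$ has the required support and mass with intensity at least $C^{-1}R^{-2}$. We ask that there is one such cluster and that no other cluster charges $[-\ell R,\ell R]$. The probability of this is at least
$$\mathbf E\Big[\langle X_{t-R^2},g\rangle\,e^{-\langle X_{t-R^2},V^{\ell R}_{R^2}\rangle}\Big]=e^{-\langle X_0,V_t^{\ell R}\rangle}\langle X_0,u_t\rangle,\qquad g=C^{-1}R^{-2}1_{[-R,R]} .$$
Here $\partial_ru=\frac12u''-V_r^{\ell R}u$ and $u_{R^2}=g$. The identity follows by differentiating the Laplace functional.

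Since $V^{\ell R}_r\le2/r$, we have $u_{r_1}\ge C^{-1}R^3r_1^{-5/2}$ on $\{|y|\le L_0\sqrt{r_1}\}$. The maximum principle then gives
$$u_t\ge C^{-1}R^3r_1^{-1-\alpha/2}\Psi_t\ge C^{-1}R^{1-\alpha}\ell^{-3}\qquad\text{on }[-A-1,A+1].$$
As $X_0$ is standard, the claim follows. ∎

### 3.3. Amplification

For a large integer $n$, put
$$G=n^{\alpha/100},\qquad K=n^2G^2,\qquad p_*=n^{\alpha-1}G^{-10},\qquad q_*=\frac{p_*}{4KG}.$$
Let $b=10^{-5}\alpha$ and $\beta=100b^2$, and fix $d_0>0$ with $bd_0^b\le\beta/4$. In the rest of this section, $n$ is chosen large first, then $\eta$ small, and then $\epsilon$ small.

**Lemma 3.5.** *Consider a standard $(\epsilon,\delta)$-pair.*

*(i) If $|D_0|>d_0/K$, then $\mathbf P[H_1\ge n^4\eta^2]\ge1/2$.*

*(ii) Suppose $|D_0|\le d_0/K$ and $\mathbf P[H_1\ge\eta^2]\ge p_*$. Let $\sigma=\inf\{t:|D_t|\ge\eta/G\}$. Let $N_t=1$ for $t\le\sigma$ and $N_t=D_t/D_\sigma$ afterward, stopped on hitting $\{0,K\}$. Then*
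$$\mathbf P\big[N_{1+G^2}=K,\ H_{1+G^2}\ge n^4\eta^2\big]\ge q_* .$$

*Proof.* By (3.1),
$$\tfrac d{dt}[D,m]=\tfrac12D+e_1,\qquad\tfrac d{dt}[m]=m-\tfrac14\dot H+e_2,\qquad|e_1|,|e_2|\le\epsilon m .$$
As long as $\epsilon m\le b|D|/4$, the Kunita–Watanabe inequality gives
$$\dot H\ge D^2/(8m).\tag{3.4}$$
Also, $\exp(m_t/(1+t))$ is a supermartingale, so $\mathbf P[\sup_{t\le1}m_t\ge\sqrt G]\le e^{A-\sqrt G/2}$.

(i) Suppose $H_1<n^4\eta^2$. If $\eta$ is small, then outside an event of probability $1/2$ we have $|D|\ge d_0/2K$ and $m\le G$ on $[0,1]$. In that case (3.4) gives $H_1\ge d_0^2/(32K^2G)>n^4\eta^2$, a contradiction.

(ii) We have $\mathbf P[H_1\ge\eta^2,\sigma>1]\le Ce^{-G^2/C}$, since $D$ is a time-changed Brownian motion. So the event $\{\sigma\le1,\ m_\sigma\le\sqrt G\}$ has probability at least $p_*/2$. Condition on it, and assume by symmetry that $D_\sigma>0$. Then $\eta/G\le D_\sigma\le d_0/K$.

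Stop when $D/D_\sigma$ leaves $(1/K,K)$, when $m$ reaches $G$, or at time $\sigma+G^2$, whichever comes first. Until then, $D\le d_0$ and $\epsilon m\le bD/4$. Put
$$f=\frac{D^{1+\beta}}{1+m^b},\qquad y=\frac{m^b}{1+m^b},\qquad y_*=by\big(1+b(2y-1)\big)\in[0,2by].$$
By Itô's formula, the drift of $f$ divided by $f$ equals
$$\frac{\beta(1+\beta)}2\frac{\dot H}{D^2}-(1+\beta)\frac{by}m\Big(\frac12+\frac{e_1}D\Big)+\frac{y_*}{2m^2}\Big(m-\frac{\dot H}4+e_2\Big).$$
We bound this in three parts.

- Since $y\le m^b$ and $D\le2m$, we have $y_*/(8m^2)\le bD^{b-2}\le\beta/(4D^2)$. By (3.4), the terms containing $\dot H$ add up to at least $\beta/(32m)$.
- The terms containing $e_1$ or $e_2$ add up to at least $-b^2/m$.
- The remaining terms add up to $(b^2y(2y-1)-\beta by)/(2m)\ge-b^2/m$.

The total is at least $b^2/m\ge b^2/G$. Thus the stopped process $e^{-b^2(t-\sigma)/G}f_t$ is a submartingale.

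Let $P$ be the conditional probability of stopping at $D=KD_\sigma$. Use $D^{1+\beta}\le(KD_\sigma)^\beta D$ and the martingale property of $D$ to get
$$\tfrac12G^{-b/2}\le K^{1+\beta}P+K^{-1}+K^\beta G^{-b}+K^\beta e^{-b^2G}.$$
Since $K^\beta\le G^{0.3b}$, this gives $P\ge1/(KG)$ for large $n$.

On this event, $D$ has moved by at least $n^2G\eta/2$ since time $0$. Such a move with $H<n^4\eta^2$ has probability at most $2e^{-G^2/8}$. ∎

### 3.4. Induction on scales (proof of Proposition 3.2)

Let $\mathcal P(\delta)$ be the assertion of the proposition for a given $\delta$.

*Step 0: large $\delta$.* Where $Z\le\delta/2$, we have $c=0$ and hence $h\ge Z$. Thus
$$H_1\ge\int_0^1m_t\,dt-\frac2\delta\int_0^1\langle Z_t^2,1\rangle\,dt .$$
The mild equation gives $\mathbf E\langle Z_t^2,1\rangle\le Ct^{-1/2}$. By Doob's inequality, $m\ge1/2$ on $[0,1/(32A)]$ with probability at least $3/4$. So $\mathcal P(\delta)$ holds for all large $\delta$, provided $\eta^2\le1/(128A)$.

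It remains to show that $\mathcal P(n\delta)$ implies $\mathcal P(\delta)$. Assume $\mathcal P(n\delta)$, and suppose that some standard $(\epsilon,\delta)$-pair satisfies
$$\mathbf P[H_1\ge\eta^2]<p_* .\tag{3.5}$$
Take the times $t_k=3G^2k/n^2$ with $[t_k,t_{k+1}]\subset[1/2,1]$, and the points $x_j=5G^3j/n\in[0,1]$. There are at most $n$ points $x_j$. The number of pairs $(k,j)$ lies between $n^3/(35G^5)$ and $n^3$. The fields
$$U^{kj}_t(x)=nU_{t_k+t/n^2}(x_j+x/n),\qquad U'^{kj}_t(x)=nU'_{t_k+t/n^2}(x_j+x/n)$$
form an $(\epsilon,n\delta)$-pair. This rescaling multiplies increments of $H$ by $n^4$.

*Step 1: almost isolated colonies.* Choose smooth functions with
$$1_{[-a_0,a_0]}\le\phi_1\le1_{[-a_0-1,a_0+1]},\qquad1_{[-4G^3,4G^3]}\le\phi_1+\phi_2\le1_{[-5G^3,5G^3]} .$$
Then $\phi_2\ge0$. Put
$$I_{kj}=\big\{\langle Z_0^{kj},\phi_1\rangle\in(100,200),\ \langle Z_0^{kj},\phi_2\rangle<n^{-20}\big\}.$$
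We claim that $\mathbf P[I_{kj}]\ge8p_*$.

Let $g:[0,\infty]^2\to[0,1]$ be continuous, equal to $1$ on $[110,190]\times\{0\}$, and zero off $(100,200)\times[0,n^{-20})$. Approximate $g$ within $n^{-2}$ by a polynomial in $(e^{-u_1},e^{-u_2})$. Evaluate this polynomial at the two rescaled masses of $X_{t_k}$, and let $\Phi(r,\mu)$ be its expectation given $X_r=\mu$. By Lemma 3.4 with $R=1/n$ and $\ell=5G^3$, we have $\Phi(0,Z_0)\ge10p_*-n^{-2}$.

The function $\Phi$ is a finite combination of terms $e^{-\langle\mu,V_{t_k-r}\phi\rangle}$, with coefficients and $\|\phi\|_\infty$ bounded in terms of $n$. By (3.2), the drift of $\Phi(r,Z_r)$ is bounded in modulus by $C_n(\epsilon m+\dot H)$. Stopping when $H$ reaches $\eta^2$ gives
$$\mathbf P[I_{kj}]+\mathbf P[H_1\ge\eta^2]\ge10p_*-2n^{-2}-C_n(\epsilon A+\eta^2).$$
Since $p_*\ge1/n$, the claim follows from (3.5).

*Step 2: isolation.* Apply Lemma 3.3 to the rescaled pair, with $L=2G^3$ and $\zeta_0=3G^2$. Call the resulting stopping time $\zeta_{kj}$. On $I_{kj}$, all but $n^{-20}$ of the rescaled mass starts at distance at least $G^3$ from $F^+$. The mean rescaled total mass is at most $An^2$. Part (i) of the lemma and Gaussian tail bounds give
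$$\mathbf P[I_{kj},\ \zeta_{kj}<3G^2]\le n^{-10}.\tag{3.6}$$

Let $s_k=t_k+n^{-2}$. Call $(k,j)$ *ready* if $I_{kj}$ occurs, $Z_1^{kj}$ vanishes on $F$, and $Z_1^{kj}1_{[-L,L]}$ is standard. This event belongs to $\mathcal F_{s_k}$. On $I_{kj}$, the conditional mean of $\langle Z_1^{kj},1_{[-L,L]}\rangle$ is at most $201$, up to a Gaussian tail term of mean below $n^{-10}$. Lemma 3.3(ii), Markov's inequality, (3.5) and (3.6) therefore give
$$\mathbf P\big[(k,j)\text{ is ready},\ H_{s_k}<\eta^2\big]\ge2p_* .\tag{3.7}$$

*Step 3: one time step.* Condition on $\mathcal F_{s_k}$. Let $J$ be the set of $j$ for which $(k,j)$ is ready. Let $e_j$ be the conditional probability that $\zeta_{kj}<3G^2$. We claim that
$$\mathbf P\big[H_{t_{k+1}}-H_{s_k}\ge\eta^2\,\big|\,\mathcal F_{s_k}\big]\ge\tfrac12|J|q_*-\sum_{j\in J}e_j .\tag{3.8}$$

By Lemma 3.3(iii), each $j\in J$ yields a standard $(\epsilon,n\delta)$-pair. If one of these pairs is in case (i) of Lemma 3.5, then (3.8) follows because $nq_*\le1$.

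Otherwise, $\mathcal P(n\delta)$ and Lemma 3.5(ii) apply to all of them. Let $N^j$ be the corresponding martingale, stopped when its window ceases to be isolated. There is an event of conditional probability at least $q_*-e_j$ on which $N^j$ reaches $K$ and $H_{t_{k+1}}-H_{s_k}\ge\eta^2$.

The windows are disjoint, so the $N^j$ are orthogonal. They take values in $[0,K]$ and start at $1$. Hence two given ones both reach $K$ with probability at most $K^{-2}$. Since $nK^{-2}\le q_*/2$, Bonferroni's inequality gives (3.8).

*Step 4: summation.* The events $\{H_{s_k}<\eta^2\le H_{t_{k+1}}\}$ are disjoint. By (3.6)–(3.8),
$$\mathbf P[H_1\ge\eta^2]\ge p_*q_*\frac{n^3}{35G^5}-n^{-7}=p_*\frac{n^\alpha}{140G^{18}}-n^{-7}>p_* ,$$
because $n^\alpha=G^{100}$. This contradicts (3.5). ∎

## 4. Coupled solutions cannot stay proportional (proof of Proposition 2.3)

Let $\mathcal C$ be the space of continuous functions $f$ with $e^{-2|x|}f(x)\to0$ at infinity, normed by $\sup_xe^{-2|x|}|f(x)|$. Write $I=[-1,1]$.

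*Step 1: a limit coupling.* Suppose that the proposition fails for some $\varepsilon$. By (F3), there is a sequence of couplings, indexed by $\nu$, with $\langle\bar Y_0,w\rangle=\langle\bar Y'_0,w\rangle=1$ and
$$\mathbf E\int_0^1\!\!\int_Ic^\nu\ge\varepsilon,\qquad\mathbf E\int_0^2\mathcal D^\nu_t(0)\,dt\to0 .$$
Here we used that $\mathbf E\int_Ia_t\le Ct^{-1/2}$, by (F1).

By (F2), the $k$-th moments are bounded by $(C_kt^{-1/2}e^{|x|})^k$. So a subsequence converges in law in $C((0,2],\mathcal C^4)$. The limit $(Y,Y')$ consists of two solutions for a common filtration. Since $\int_I(\sqrt{aa'}-c)\le\mathcal D(0)$, their cross bracket density on $I$ is $\sqrt{aa'}$. Almost surely, for all $t\in(0,2]$,
$$\sqrt{a_t}\ \text{ and }\ \sqrt{a'_t}\ \text{ are linearly dependent on }I.\tag{4.1}$$
Moreover, $\mathbf E\int_0^1\int_I\sqrt{aa'}>0$. So for some $t_0\in(0,1]$, the support of the law of $(Y_{t_0},Y'_{t_0})$ contains a point $(f,f')$ whose four components are positive on some interval $J=[x_0-2r,x_0+2r]\subset I$.

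*Step 2: steering.* Let $\kappa$ be continuous and zero off the interior of $J$. Assume that $\sqrt{f_1}+\kappa\sqrt{f_2}$ and $\sqrt{f_1'}+\kappa\sqrt{f_2'}$ are positive on $J$. Put
$$f^\kappa=\big((\sqrt{f_1}+\kappa\sqrt{f_2})^2,\ f_2\big),$$
and define $f'^\kappa$ in the same way. We claim that every neighborhood of $(f^\kappa,f'^\kappa)$ has positive probability at some time $t_1\le3/2$.

Choose a compact subset of $(0,\infty)$ whose interior contains all values on $J$ of $f^{u\kappa}$ and $f'^{u\kappa}$, for $0\le u\le1$. On $[t_0,t_0+\theta]$, change the measure by the stochastic exponential of $\iint2\theta^{-1}\kappa\,a^{-1/2}\,dM_1$. Stop this integral when one of the four fields leaves the compact set on $J$. Until then, $Y_1$ and $Y_1'$ acquire the drifts $2\theta^{-1}\kappa\sqrt a$ and $2\theta^{-1}\kappa\sqrt{a'}$, while $Y_2$ and $Y_2'$ acquire none.

The time integral of these drifts is bounded. So the moment bounds hold under the new measure uniformly in $\theta$. Consequently the stochastic convolutions over $[t_0,t_0+\theta]$ tend to zero in $\mathcal C$, in probability, as $\theta\to0$.

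Now $u\mapsto f_1^{u\kappa}$ solves $\dot y=2\kappa\sqrt{yf_2}$, and the square root is Lipschitz on the compact set. Condition on the state at time $t_0$ being within $\rho$ of $(f,f')$, for a small $\rho$. The mild equation and Gronwall's lemma show that, with probability tending to one, no stopping occurs and the state at $t_0+\theta$ is within $C\rho+o(1)$ of $(f^\kappa,f'^\kappa)$. The two measures are equivalent, so the claim follows.

*Step 3: proportionality.* Property (4.1) defines a closed set of states. It therefore holds for $(f,f')$ and for each $(f^\kappa,f'^\kappa)$. The first case gives $\sqrt{f_1'f_2'}=\lambda\sqrt{f_1f_2}$ on $J$, for some $\lambda>0$. The second gives
$$\sqrt{f_1'f_2'}+\kappa f_2'=\lambda\big(\sqrt{f_1f_2}+\kappa f_2\big)\quad\text{on }J,$$
with the same $\lambda$, because $\kappa$ vanishes at the endpoints of $J$. Hence $f_2'=\lambda f_2$, and then $f_1'=\lambda f_1$, on $J$. Divide the second solution of every coupling by $\lambda$. We may thus assume $f'=f$ on $J$.

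*Step 4: an isolated colony.* Let $\epsilon,\eta,p_*$ be as in Proposition 3.2, and put $\gamma_0=f_2(x_0)$. Let $\varphi\ge0$ be continuous, supported in $[-1,1]$, with integral $150$. For small $R$, choose $\kappa$, bounded uniformly in $R$, such that
$$f_1^\kappa(x)=\gamma_0R\,\varphi\big((x-x_0)/R\big)+R^2\qquad\text{for }|x-x_0|\le r .$$
Let $O$ be the open ball of radius $R^2$ about $(f^\kappa,f'^\kappa)$. By Step 2, there is a time $t_1$ at which the $\nu$-th coupling lies in $O$ with probability bounded away from zero as $\nu\to\infty$.

Consider the $\nu$-th coupling, conditioned on this event, and put
$$U_t(x)=(\gamma_0R)^{-1}Y_{1,t_1+R^2t}(x_0+Rx).$$
Define $U'$ likewise. Write $\hat a,\hat a',\hat c$ for the bracket densities of these fields, so that $\hat a=UY_2/\gamma_0$. We have $U_0=\varphi+O(R)$ on $[-r/R,r/R]$, and $U_0(x)\le CR^{-1}e^{2R|x|}$ everywhere. The same holds for $U'_0$.

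Fix $L\ge A+2$ and $\epsilon'>0$. The states in $O$ are bounded in $\mathcal C$, uniformly in $R$. By the mild equation, the following hold with probability $1-o(1)$ as $R\to0$, uniformly in $\nu$, throughout $[t_1,t_1+2R^2]$:

(a) $Y_2/\gamma_0$ and $Y_2'/\gamma_0$ lie in $[1-\epsilon,1+\epsilon]$ on $x_0+[-(L+2)R,(L+2)R]$;

(b) at the point $x_0+2r$, we have $a\ge f_1f_2/2$ and $|a'/a-1|\le\epsilon'$.

Apply Lemma 3.3, with $\zeta_0$ the minimum of $2$ and the first rescaled time at which (a) fails. The conditional means of $U_t$ and $U_t'$ are $S_t\varphi+o(1)$ on compact sets. Take $L$ large and then $R$ small. Then:

- $\zeta<2$ has probability at most $p_*/10$;
- with probability at least $1/2$, part (iii) of the lemma produces a standard pair;
- with $C_0=10^4/p_*$, the event that (a) holds and $\int_1^2\int_{-L}^L\hat a>C_0$ has probability at most $p_*/10$.

By Proposition 3.2, with probability at least $p_*/5$, both (b) and
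$$\int_1^2\!\!\int_{-L}^L(\hat a+\hat a'-2\hat c)\ge\eta^2,\qquad\int_1^2\!\!\int_{-L}^L\hat a\le C_0$$
hold. Choose $\epsilon'$ with $\epsilon'^2C_0<\eta^2/2$; this does not depend on $L$ or $R$.

Now fix $R$ and let $\nu\to\infty$. We have $\iint(\sqrt{\hat a\hat a'}-\hat c)\to0$ in $L^1$. By the portmanteau theorem, the limit coupling satisfies, with positive probability, (b) together with
$$\int_1^2\!\!\int_{-L}^L\big(\sqrt{\hat a}-\sqrt{\hat a'}\big)^2\ge\eta^2/2,\qquad\int_1^2\!\!\int_{-L}^L\hat a\le C_0 .$$
But (4.1) and (b) give $a'_t=\mu_ta_t$ on $I$, with $|\mu_t-1|\le\epsilon'$. So the first integral is at most $\epsilon'^2C_0<\eta^2/2$. This is a contradiction. ∎

## 5. The cross bracket vanishes (proof of Proposition 2.4)

By (F3), we pass to rate $1$. Then $\|\bar Y_0\|_\infty\le C/\gamma$ and $\tau\le\gamma^2t$. Up to time $\tau$, the total masses, $\Lambda$ and $\Lambda'$ are at most $K$. Constants may now depend on $K$, $t$ and $Y_0$, but not on $\gamma$ or on the coupling.

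We first bound the cross bracket by the defect.

**Lemma 5.1.** *For every $\varepsilon>0$,*
$$\mathbf E\int_0^\tau\langle c_r,1\rangle\,dr\le\varepsilon+C_\varepsilon\,\mathbf E\int_0^{\tau+3}\langle\mathcal D_r,1\rangle\,dr+C/\gamma .$$

*Proof.* Let $N_{i,r}(x)=\langle Y_{i,r},w(\cdot-x)\rangle$ and $\Pi=N_1N_2$. We first work at $x=0$, with arbitrary initial states. The process $e^{-r}\Pi_r$ is a supermartingale, and $\mathbf E\int_0^1\langle a_r,w^2\rangle\,dr\le C\Pi_0$ by (F1).

For $\kappa\in(0,1)$, put $\Phi(z)=\kappa z_1^2z_2/(\kappa z_2+z_1)$. Then
$$0\le\Phi\le\kappa z_1z_2,\qquad z_i|\partial_i\Phi|\le2\Phi,\qquad\Delta\Phi\ge\tfrac141_{\{z_1\le\kappa z_2\}}-2\kappa^2 .$$
Itô's formula for $\Phi(N_1,N_2)$, and the same with the types exchanged, give
$$\mathbf E\int_0^11\{N_1/N_2\notin[\kappa,1/\kappa]\}\,\langle a_r,w^2\rangle\,dr\le C\kappa\,\Pi_0 .$$

Let $\sigma$ be the first time at which both $N_1/N_2$ and $N_1'/N_2'$ lie in $[\kappa,1/\kappa]$. Before $\sigma$, we use $c\le\sqrt{aa'}$ and the Cauchy–Schwarz inequality. At $\sigma$, we have
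$$(N_1+N_2)(N_1'+N_2')\le2\kappa^{-1}(\Pi+\Pi'),$$
and we apply Proposition 2.3 with $\varepsilon=\kappa^2$. Together these give
$$\mathbf E\int_0^1\!\!\int_{-1}^1c\le C\sqrt\kappa\,(\Pi_0+\Pi_0')+C_\kappa\,\mathbf E\int_0^3\mathcal D_r(0)\,dr .$$
Apply this conditionally at every $(r,x)$ with $r<\tau$, and integrate over $r$ and $x$. The first unit of time contributes at most $C/\gamma$ to the cross bracket.

It remains to show that $\mathbf E\int_0^\tau\langle\Pi_r,1\rangle\,dr\le C$. Put $k=w*w$ and $k_*(y)=\int(|u|-|y|)_+k(u)\,du$. Then $k_*$ is bounded and $k_*''=2k-2\|k\|_1\delta_0$. After mollifying $k_*$, Itô's formula shows that
$$\iint Y_{1,r}(y)Y_{2,r}(y')\,k_*(y-y')\,dy\,dy'-2\int_0^r\langle\Pi_u,1\rangle\,du+2\|k\|_1\Lambda_r$$
is a local martingale. Stopping at $\tau$ gives the bound. ∎

For $T=\theta\gamma^2$ with $\theta\in(0,1)$, put
$$B(T)=T^{-1/2}\,\mathbf E\int_0^\tau\langle S_TY_{1,r}\,S_TY_{2,r},1\rangle\,dr ,$$
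and define $B'(T)$ from $Y'$. We shall repeatedly use
$$\int_0^T\|p_u\|_2^2\,du\le\sqrt T,\qquad T^{-1/2}\int_0^T\langle S_uY_{1,0}\,S_uY_{2,0},1\rangle\,du\le C\sqrt\theta .\tag{5.1}$$

**Lemma 5.2.** *For $T\ge16$,*
$$\mathbf E\int_0^{\tau+3}\langle\mathcal D_r,1\rangle\,dr\le C\big(B(T)+B'(T)+\sqrt\theta+1/T\big).$$

*Proof.* Fix $(s,x)$. Write $\xi=\xi^{s,x}$, define $\xi'$ likewise, and put $\Psi=\sqrt{\xi_1\xi_2\xi_1'\xi_2'}$. By Itô's formula, $\Psi$ is a nonnegative supermartingale with drift
$$-\frac18\sum_{i=1}^2\frac\Psi{\xi_i\xi_i'}\Big\langle\frac{\xi_i'}{\xi_i}a+\frac{\xi_i}{\xi_i'}a'-2c,\ p_{s-r}(x-\cdot)^2\Big\rangle .$$
If $\Psi$ vanishes, then one type is extinct in one of the solutions, and $\mathcal D=0$ from then on.

The two factors $\Psi/(\xi_i\xi_i')$ have product $1$, so one of them is at least $1$. For every $\mu>0$, the function $\mu a+\mu^{-1}a'-2c$ is nonnegative, and its integral over $[y-1,y+1]$ is at least $2\mathcal D(y)$. So for $u=s-r\ge4$, the drift is at most
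$$-\frac1{Cu}\int_{|y-x|\le\sqrt u/2}\mathcal D_r(y)\,dy .$$

Run $\Psi$ from time $(s-T)_+$ to time $s$, stopped at $\tau+3$, and integrate over $(s,x)$. We obtain
$$\frac1C\int_4^T\frac{du}{\sqrt u}\ \mathbf E\int_0^{\tau+3}\langle\mathcal D_r,1\rangle\,dr\le\mathbf E\iint1_{\{s-T<\tau+3\}}\,\Psi^{s,x}_{(s-T)_+}\,dx\,ds .$$
Now use $2\Psi\le\xi_1\xi_2+\xi_1'\xi_2'$. The points with $s\le T$ are covered by (5.1). Those with $s-T\in[\tau,\tau+3]$ contribute at most $CT^{-1/2}$, by (F1). The rest contribute at most $\sqrt T\,(B(T)+B'(T))$. Divide by $\sqrt T$. ∎

**Lemma 5.3.** *For every $\varepsilon>0$ there is a finite set $\Theta\subset(0,\varepsilon)$ with the following property. For all large $\gamma$ and every coupling, some $\theta\in\Theta$ satisfies $B(\theta\gamma^2)+B'(\theta\gamma^2)\le\varepsilon$.*

*Proof.* *Step 1: small local masses.* Let $B(T,\kappa)$ be $B(T)$ with the integrand restricted to $\{\sqrt T\,|S_TY_r(x)|\le\kappa\}$. We claim that, for fixed $\theta$ and $\kappa<1/2$,
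$$B(T,\kappa)\le\frac C{\log(1/\kappa)}+o(1)\qquad\text{as }\gamma\to\infty .\tag{5.2}$$
The function $g(z)=z_1z_2\log(1+1/(T|z|^2))$ satisfies
$$|\Delta g|\le C,\qquad g\le CT^{-1/2}|z|,\qquad g\le CT^{-1/4}(z_1z_2)^{1/2}|z|^{1/2}.$$
Apply Itô's formula to $g(\xi^{s,x}_r)$ from time $s-T$ to time $s\wedge\tau$, and integrate over $(s,x)$. By (5.1),
$$\mathbf E\int_0^\tau\langle g(S_TY_r),1\rangle\,dr\le\mathbf E\int_0^\tau\langle g(Y_r),1\rangle\,dr+\mathbf E\int_0^T\langle g(S_uY_\tau),1\rangle\,du+C\sqrt T .$$
By the Cauchy–Schwarz inequality and $\Lambda_\tau\le K$, the first term on the right is at most $CT^{-1/4}\gamma=o(\sqrt T)$. The second is at most $C\sqrt T$. This proves (5.2).

*Step 2: large local masses.* Fix $\kappa_0$ so that the first term in (5.2), with $\kappa=\kappa_0$, is at most $\varepsilon/8$. Since $|S_TY_r|\le K/\sqrt T$ for $r\le\tau$, we have $B(T)\le B(T,\kappa_0)+K^2n(T)$, where
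$$n(T)=T^{-3/2}\iint\mathbf P[E_{s,x}]\,dx\,ds,\qquad E_{s,x}=\big\{0\le s-T<\tau,\ |\xi^{s,x}_{s-T}|>\kappa_0/\sqrt T\big\}.$$
We must make $n(T)$ small.

We may assume $K\ge1$. Let $\kappa_1<\kappa_0$ be chosen below, and put
$$R=(2K/\kappa_0)^2,\qquad R'=2R(2K/\kappa_1)^2,$$
$$r_0=s-T,\quad r_1=s-RT,\quad r_2=s-2RT,\quad r_3=s-R'T .$$
Stop $\xi=\xi^{s,x}$ and $\Lambda$ at $\tau$, and extend them as constants to negative times. If $\theta$ is small, then $|\xi_r|\le K/\sqrt{s-r}$ for $r_3\le r\le\tau$. We split $E_{s,x}$ into two parts.

*(a) The part where $\sqrt{2RT}\,|\xi_{r_2}|\le\kappa_1$.* Planar Brownian motion started at $z$ reaches modulus $u\ge2|z|$ before leaving the quadrant with probability at most $Cz_1z_2/u^2$. (Map the quadrant to the half-plane by squaring.) So this part contributes to $n(T)$ at most
$$C_{\kappa_0}\big(B(2RT,\kappa_1)+\sqrt\theta\big).$$
By (5.2), this is as small as we wish if $\kappa_1$ and $\theta$ are small and $\gamma$ is large. Fix $\kappa_1$ accordingly.

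*(b) The remaining part.* By the choice of $R$ and $R'$, the process $\xi$ now moves by at least $u=\kappa_1/(4\sqrt{RT})$ on each of $[r_3,r_2]$ and $[r_1,r_0]$. Let $A_1$ and $A_2$ be the increments of its clock on these two intervals.

For $\rho>0$, the fourth moment inequality for martingales bounds the probability of such a move with $A_i\le\rho u^2$ by $C\rho u^{-2}\mathbf EA_i$. By (5.1), these events contribute at most $C_{\kappa_0,\kappa_1}\rho$ to $n(T)$. Fix $\rho$ so that this is small.

On what is left of $E_{s,x}$, we have $1\le(\rho u^2)^{-2}A_1A_2$. Moreover,
$$A_2\le T^{-1}(\Lambda_{r_0}-\Lambda_{r_1}),\qquad\int A_1\,dx\le T^{-1/2}(\Lambda_{r_2}-\Lambda_{r_3}).$$
Integrating over $s$ bounds the last contribution by
$$C_{\kappa_0,\kappa_1,\rho}\ \mathbf E\int_0^\tau\!\!\int_0^\tau1\{RT\le r'-r\le R'T\}\,d\Lambda_r\,d\Lambda_{r'} .\tag{5.3}$$

Finally, let $\Theta=\{\theta_0(2R')^{-j}:1\le j\le j_0\}$, with $\theta_0$ small. The corresponding intervals $[RT,R'T]$ are disjoint. So the double integrals in (5.3), summed over $\Theta$ and over both solutions, are at most $2K^2$. For large $j_0$, some $\theta\in\Theta$ makes (5.3) small for both solutions. ∎

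*Proof of Proposition 2.4.* By Lemmas 5.2 and 5.3,
$$\mathbf E\int_0^{\tau+3}\langle\mathcal D_r,1\rangle\,dr\to0\qquad\text{as }\gamma\to\infty,$$
uniformly over couplings. Lemma 5.1 completes the proof. ∎
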